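\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\BG}{B\overline{\Gamma}_1}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\head}[1]{\bigskip\begin{center}{\large\textbf{#1}}\end{center}}
\newcommand{\stat}[1]{\par\bigskip\textbf{#1}}
\newcommand{\pf}{\par\medskip\textbf{Proof.} }

\begin{document}

\begin{center}
{\large\textbf{A REALIZATION PROBLEM FOR THE GODBILLON--VEY CLASS}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{Abstract.} We show that on a closed connected manifold of Euler characteristic zero, every real cohomology class of degree three is the Godbillon--Vey class of a $C^\infty$ foliation of codimension one. The same holds for Haefliger structures on any finite complex. Consequently, Morita's discontinuous invariants $H_{3k}(\BG;\Z)\to\Lambda^k_\Q\R$ are surjective for all $k$, and $S^3\times S^3$ carries foliations with rationally independent Godbillon--Vey numbers. This answers questions of Gelfand, Feigin and Fuks, and of Morita.

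\bigskip

\textbf{Mathematics Subject Classification:} 57R32, 57R30, 58D05, 39B22.

\textbf{Keywords:} foliation; Godbillon--Vey class; discontinuous invariant; Cauchy functional equation; multiadditive function.

\head{1. Introduction}

We study a question that goes back to Gelfand, Feigin and Fuks \cite{GFF} and was developed by Morita \cite{Mo85} (see also \cite{Mo17}). Let $\BG$ be the classifying space of cooriented $C^\infty$ Haefliger structures of codimension one, and let $\gv\in H^3(\BG;\R)$ be the Godbillon--Vey class. Take a finite complex $M$ and a class $u\in H^3(M;\R)$. Must there be a map $f:M\to\BG$ with
\[
f^*\gv=u\ ?\tag{1.1}
\]
When $M$ is a closed connected manifold of Euler characteristic zero, this amounts by \cite{Th76} to asking for a foliation with Godbillon--Vey class $u$.

The answer is easy if the periods of $u$ are rational multiples of one number. Then $u$ is induced from $S^3$, and Thurston \cite{Th72} realized every class on $S^3$. Two rationally independent periods already present a difficulty. On $S^3\times S^3$ the class is a pair of numbers $(a,b)$, and by \cite{GFF} the ratio $a:b$ cannot change in a smooth family of foliations. Thus an irrational ratio cannot be reached by deforming the known examples.

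Morita related the problem to the Cauchy functional equation. An additive function $\varphi:\R\to\Q$ is discontinuous unless it is zero, but it still defines a class $\varphi(\gv)\in H^3(\BG;\Q)$. Although $\gv^2=0$, a product $\varphi_1(\gv)\cdots\varphi_k(\gv)$ has no evident reason to vanish. These products are recorded by the \textit{discontinuous invariants}
\[
\gv_k:H_{3k}(\BG;\Z)\longrightarrow H_{3k}(K(\R,3);\Z)=\Lambda^k_\Q\R .\tag{1.2}
\]
Morita asked whether they are nontrivial, and whether they are onto.

For $k=1$ surjectivity is Thurston's theorem. Tsuboi \cite{Ts84} showed that $\gv_1$ splits, and Kitano, Mitsumatsu and Morita \cite{KMM} recently obtained a real analytic splitting. Nontrivial discontinuous invariants are known for certain diffeomorphism groups, whose homology carries a product \cite{Mo85,Na}. For piecewise linear foliations of $S^3\times S^3$, on the other hand, Tsuboi \cite{Ts92} proved that the two discrete Godbillon--Vey numbers are always rationally dependent. To our knowledge, (1.2) was not known to be nonzero for any $k\geq2$.

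We prove that (1.1) always has a solution, so that (1.2) is onto for every $k$. The guiding idea comes from the work of Aliev and Ismailov \cite{AI} on ridge functions. They show that the irregular part of a representation is built from multiadditive functions. Such functions become ordinary polynomials on rational vectors, and density of the rationals finishes the argument. In our problem the $k$-th obstruction is an alternating $k$-additive function of $k$ real numbers. For $k\geq2$ it therefore vanishes at rational points. Its values lie in a homotopy group, where continuity has no meaning. We replace the passage to the limit by an infinite composition of diffeomorphisms, with one factor for each step of a binary approximation.

Several other ideas are borrowed. Infinite compositions were used in group homology by Mather \cite{Ma71} and, for smooth diffeomorphisms, by Tsuboi \cite{Ts81}. Expressing completeness as invertibility of $1-\text{shift}$, and exploiting it through tails of expansions, follows Clausen and Scholze \cite{CS}. Our extension (2.2) is modelled on Wagoner's delooping \cite{Wa}, and dilations were applied to periodic diffeomorphisms by Morita \cite{Mo84}. The initial cycle is Thurston's, made from two copies of $SL_2(\R)$ (see \cite{Bo,KMM,Ts84}).

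\head{2. Families of small diffeomorphisms}

An infinite composition requires cycles that tend rapidly to the identity while their combinatorial size stays bounded. We keep track of both conditions by treating a whole family of diffeomorphisms as one group element.

\stat{Definition 2.1.} An \textit{index set} is a set $I$, of cardinality at most the continuum, with a \textit{weight} $\nu:I\to\N$. Families over $I$ and maps between index sets are germs at $\nu=\infty$. Thus all statements about them are meant for sufficiently large weight. The category $\cS$ consists of index sets and maps preserving the weight. In the category $\cJ$ maps may change the weight by a bounded amount. A \textit{sheaf} on either category is a contravariant functor taking finite disjoint unions to products.

\bigskip

The set $\N$ with $\nu=\id$ is the final object of $\cS$. Sheaves of $\Q$-vector spaces form an abelian category, in which exactness is checked on each $I$. A presheaf is made into a sheaf by taking the direct limit over finite partitions of $I$, and tensor products are formed in this way. The free sheaf $\Q[I]$ satisfies $\mathrm{Hom}(\Q[I],F)=F(I)$, so it is projective. A product $\Q[I]\otimes\Q[I']$ is a sum of such sheaves, given by the sets of pairs with a prescribed difference of weights (zero in the case of $\cS$).

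Let $[F,E]^{\cS}_q$ and $[F,E]^{\cJ}_q$ denote the morphisms $F[q]\to E$ in the two derived categories. Adding $1$ to all weights is a self-equivalence of $\cS$, which in $\cJ$ is isomorphic to the identity. If $F$ and $E$ are defined on $\cJ$, it induces an automorphism $T$ of $[F,E]^\cS_q$. There is an exact sequence
\[
\cdots\to[F,E]^\cJ_q\to[F,E]^\cS_q\xrightarrow{\,1-T\,}[F,E]^\cS_q\to[F,E]^\cJ_{q-1}\to\cdots.\tag{2.1}
\]
Indeed, on restriction to $\cS$ the sheaf $\Q[I]$ of $\cJ$ becomes the sum of the free sheaves on all integer shifts of $I$. Hence $1-T$ is onto on $\mathrm{Hom}_\cS(\Q[I],E)$, with kernel $E(I)$. Applying this to a resolution of $F$ gives (2.1).

\stat{Definition 2.2.} A real family $a$ is \textit{rapid} if $|a|=O(\nu^{-p})$ for all $p$. It is \textit{exponentially small} if $|a|\leq2^{-c\nu}$ for some $c>0$. These families form sheaves $\mathcal R$ and $\E$ on $\cJ$. A \textit{scale} is a nonincreasing rapid sequence $L=L(\nu)$ of integer powers of $2$. We write $a\prec L$ if $|a|=O(L^p)$ for all $p$.

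\bigskip

A diagonal argument gives two facts. Countably many rapid families are all $\prec L$ for one scale $L$. Countably many families $\prec L$ are all $\prec\ell$ for one scale $\ell\prec L$; take $\ell=L^{p(\nu)}$ with $p(\nu)$ growing slowly.

A sheaf on $\cS$ has \textit{countable type} if it has a resolution by countable sums of sheaves $\Q[I]$. The sheaf $\E$ has countable type. Indeed, as a sheaf of sets it is represented by the increasing sequence of index sets $\{(\nu,a):|a|\leq2^{-\nu/m}\}$, $m=1,2,\dots$. The free sheaf on such a union is a countable sum of sheaves $\Q[I]$. It is also again such a union, as one sees by bounding the number of terms and the heights of the coefficients in a linear combination. So the standard resolution $\E\leftarrow\Q[\E]\leftarrow\Q[\Q[\E]]\leftarrow\cdots$ is of the required kind. Its tensor powers show that $\E^{\otimes k}$ has countable type.

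For a diffeomorphism $g$ of $\R$, let $\|g\|_r$ be the uniform $C^r$ norm of $g-\id$. Put $\tau_a(x)=x+a$.

\stat{Definition 2.3.} For a scale $L$, let $N_L(I)$ be the group of families of increasing $C^\infty$ diffeomorphisms of $\R$ with $\|g\|_r\prec L$ for every $r$. We use four subgroups. The constant $C$ may depend on the family, but not on the index.

1) $G_L$: the support lies in $[-CL,CL]$;

2) $K_L$: the same, with $C<1/2$;

3) $\Pi_L$: the family commutes with $\tau_L$;

4) $P_L$: the family is the identity on $(-\infty,-CL]$ and agrees with an element of $\Pi_L$ on $[CL,\infty)$.

\bigskip

These are sheaves on $\cS$, and they increase with $L$. The unions $G=\bigcup G_L=\bigcup K_L$, $\Pi=\bigcup\Pi_L$ and $P=\bigcup P_L$ are sheaves on $\cJ$. They are even functorial for all maps $f$ with $\nu\circ f\geq c\nu$, $c>0$.

If $g\in N_L$ and $\chi$ is bounded together with all its derivatives, the \textit{cut-off} $\id+\chi(x/L)(g-\id)$ lies in $N_L$. This gives exact sequences
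\[
1\to G_L\to P_L\to\Pi_L\to1,\qquad 1\to G\to P\to\Pi\to1 .\tag{2.2}
\]
It also shows that the action of $N_L$ on $G_L$ and on $K_L$ is \textit{locally inner}: on a finite subset, each element acts as an inner automorphism. Let $a$ be a rapid sequence. Cutting off $\tau_a$ at a larger scale, we see that conjugation by $\tau_a$ agrees on $G_L$ with conjugation by an element of $G(\N)$, and on $P_L$ with conjugation by an element of $P(\N)$. We shall often use the homomorphism
\[
A_L:K_L\to P_L,\qquad A_L(g)=\prod_{m\geq0}\tau_{mL}\,g\,\tau_{-mL}=g\cdot\tau_LA_L(g)\tau_{-L}.\tag{2.3}
\]

\stat{Theorem 2.1} (Herman \cite{He}; see also \cite[Section 4]{HT}). \textit{Fix a Diophantine number $\alpha$. Every $C^\infty$ diffeomorphism $f$ which commutes with $\tau_1$ and is close enough to the identity can be written as $f=\tau_\lambda\,v\,\tau_\alpha v^{-1}\tau_{-\alpha}$, where $v$ commutes with $\tau_1$. Here $\lambda$ and $v$ depend smoothly on $f$, and $(\lambda,v)=(0,\id)$ for $f=\id$.}

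\bigskip

By smoothness, for each $r$ there are $r'$ and $C$ such that $|\lambda|+\|v\|_r\leq C\|f\|_{r'}$ whenever $\|f\|_{r'}$ is small.

In $SL_2(\R)$ let $x_+(a)$ and $x_-(a)$ be the upper and lower unipotent matrices, let $d(v)=\mathrm{diag}(v,1/v)$, and let $r(t)$ be the rotation through $t$. Then
\[
r(t)=x_+(-\tan\tfrac t2)\,x_-(\sin t)\,x_+(-\tan\tfrac t2),\qquad
[d(v^{\pm1}),x_\pm(a)]=x_\pm((v^2-1)a).\tag{2.4}
\]
Matrices near $1$ act on the angular coordinate, commuting with $\tau_\pi$. Rescaling the period $\pi$ to $\ell$ gives a homomorphism $j_\ell$ from the families of matrices with $g-1\prec\ell$ to $\Pi_\ell$. It satisfies $j_\ell r(t)=\tau_{\ell t/\pi}$.

Finally, let $\Gamma$ be a sheaf of perfect groups. Take a functorial plus construction $B\Gamma(I)^+$ (see \cite{BK}), and put $\pi_q\Gamma(I)=\pi_q(B\Gamma(I)^+)\otimes\Q$. This is a sheaf. Applying Quillen's functor \cite{Qu} and passing to the associated sheaf, we get a sheaf $\fL\Gamma$ of differential graded Lie algebras. Its value on $I$ is a rational model of $B\Gamma(I)^+$, and $H_q(\fL\Gamma)=\pi_{q+1}\Gamma$. Set
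\[
h_q(F,\Gamma)=[F,\fL\Gamma]^\cS_q .
\]
Thus $h_q(\Q[I],\Gamma)=\pi_{q+1}\Gamma(I)$. An element of $h_q(\E^{\otimes k},\Gamma)$ may be viewed as a $k$-additive function with values in $\pi_{q+1}\Gamma$, given together with the homotopies that express its additivity.

\stat{Lemma 2.1.} \textit{Let $F$ have countable type. For sheaves of perfect groups on $\cS$, the functors $h_q(F,\cdot)$ have the following properties.}

(a) \textit{If homomorphisms $\varphi,\psi$ have commuting images, then $(\varphi\psi)_*=\varphi_*+\psi_*$.}

(b) \textit{Conjugation by an element of $\Gamma(\N)$ acts on $h_q(F,\Gamma)$ as the identity.}

(c) \textit{An extension with locally inner action on the kernel gives a long exact sequence.}

(d) \textit{They commute with directed unions in which every countable subfamily has an upper bound.}

\pf Part (a) follows from $B(\Gamma\times\Gamma)^+\simeq B\Gamma^+\times B\Gamma^+$. In (b), conjugation is freely homotopic to the identity, naturally in $I$. The track of the base point bounds a disc in $B\Gamma(\N)^+$, and this disc pulls back to every $I$. So the homotopy can be made pointed in a natural way. In (c) the quotient acts trivially on the homology of the kernel. By the comparison theorem for spectral sequences, the three plus constructions form a homotopy fibration (see \cite{Wa}). Quillen's equivalence turns it into an exact triangle. For (d), compute $h_q$ from a resolution of $F$ as above. Only countable products occur, and they commute with such direct limits.

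\head{3. Auxiliary results on compactly supported families}

We first check that Lemma 2.1 applies to our groups.

\stat{Lemma 3.1.} \textit{The groups $K_L(I)$, $G_L(I)$, $\Pi_L(I)$ and $P_L(I)$ are perfect.}

\pf For a scale $\ell$, let $B$ be the quotient of $G_\ell(I)$ by the subgroup generated by all $[g,g']$ and $[\tau_{c\ell},g]$, where $g,g'\in G_\ell(I)$ and $c\in\R$. We claim that $K_\ell(I)$ has trivial image in $B$.

Since $P_\ell(I)$ acts trivially on $B$, the map $p\mapsto[p,\tau_\ell]$ is a homomorphism $P_\ell(I)\to B$. It kills $G_\ell(I)$ and so defines $\iota:\Pi_\ell(I)\to B$, which is invariant under conjugation by $\tau_{\alpha\ell}$. Theorem 2.1, rescaled to the period $\ell$, gives $\iota(f)=\iota(\tau_\lambda)$ with $\lambda\prec\ell$. By (2.4), $\tau_\lambda$ is a product of three elements $j_\ell x_\pm(a)$ with $a\prec\ell$. Each is a commutator in $\Pi_\ell(I)$, as we see by taking $v^2-1=\sqrt{|a|}$. Hence $\iota=0$. The claim follows because $g=[A_\ell(g),\tau_\ell]$ for $g\in K_\ell(I)$.

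Now let $g\in K_L(I)$, and choose $\ell\prec L$ with $g\in N_\ell(I)$. Cut $g$ off at the scale $\ell$ by a periodic function equal to $1$ near $\Z$ and to $0$ near $\frac12+\Z$. This gives $g=g'g''$, where each factor is a product of pieces supported inside consecutive intervals of length $\ell$. Translate the pieces of one factor to the origin. They form a single element of $K_\ell(I')$, where $I'$ consists of the pairs of an index $i$ and an interval meeting the support of $g_i$.

By the claim, this element is a finite product of commutators $[g_1,g_2]$ and $[\tau_{c\ell},g_1]$. All the families $g_1,g_2$ involved, and their translates that occur, are supported in some $[-C\ell,C\ell]$. Sort the intervals by their number modulo an integer greater than $2C$. Within one residue class the commutator expressions can be moved back and multiplied, since their supports are disjoint. Finally, replace $\tau_{c\ell}$ by a cut-off belonging to $K_L$. Thus $g$ is a product of commutators in $K_L(I)$.

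The proof for $G_L$ is the same. The group $\Pi_L$ is generated by the periodic extensions of elements of $K_L$ and their conjugates by $\tau_{L/2}$. For $P_L$ use (2.2).

\bigskip

Let $D$ be conjugation by $x\mapsto2x$. It acts on $G$, $P$ and $\Pi$.

\stat{Lemma 3.2.} \textit{Let $F$ have countable type. Then $D$ is the identity on $h_q(F,G)$, and there is an exact sequence}
\[
0\to h_q(F,P)\to h_q(F,\Pi)\xrightarrow{\ \partial\ }h_{q-1}(F,G)\to0 .\tag{3.1}
\]

\pf By Lemma 2.1(d), a class $\eta\in h_q(F,G)$ comes from some $K_\ell$. Formula (2.3) and Lemma 2.1(a),(b) give $A_\ell\eta=\eta+A_\ell\eta$ in $h_q(F,P)$. So $\eta$ vanishes there, and (3.1) follows from (2.2).

Choose scales $\ell\prec b\prec s$, and put $M=1/b$ and $\gamma(x)=2^b(x+s)-s$. On $[-2s,2s]$ this map agrees with an element of $G(\N)$. In the coordinate $\log(x+s)$ it is translation by $b\log2$. Hence the intervals $\gamma^j[-\ell,\ell]$, $0\leq j\leq M$, are disjoint. So $\Psi(g)=\prod_{0<j<M}\gamma^jg\gamma^{-j}$ is a homomorphism $K_\ell\to G$, and
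\[
\gamma\,g\Psi(g)\,\gamma^{-1}=\Psi(g)\cdot\gamma^Mg\gamma^{-M}.
\]
Since $\gamma^M(x)=2x+s$, we get $\eta+\Psi\eta=\Psi\eta+D\eta$.

\bigskip

Give $I\times\N$ the weight $\nu(i)+n$. For a sheaf $F$ on $\cJ$ put
\[
\widehat F(I)=\varinjlim_m F(\{i\in I:\nu(i)\geq m\}\times\N).
\]
The functor $F\mapsto\widehat F$ is exact. The substitution $n\mapsto n+1$ gives a natural map $S:\widehat F\to\widehat F$, and restriction to $n=0$ gives $e:\widehat F\to F$. The next lemma is our substitute for continuity.

\stat{Lemma 3.3.} \textit{For every $q\geq2$, the difference operator $1-S$ is invertible on $\widehat{\pi_qG}$.}

\pf Let $y\in\pi_qG(I\times\N)$ and $Sy=y$. We first show that $y|_{n=0}=0$. Scales are nonincreasing, so $S$ preserves $K_\ell(I\times\N)$. Choose $\ell$ so that $y$ and the equality $Sy=y$ both come from this group. Take $\ell\prec b\prec s$, evaluate these scales at $\nu(i)$, and put
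\[
\gamma(x)=s-\frac{s-x}{1+b(s-x)} .
\]
On $[-2s,2s]$ this map agrees with an element of $G(\N)$. In the coordinate $1/(s-x)$ it is translation by $b$. Hence the intervals $\gamma^n[-\ell,\ell]$, $n\geq0$, are disjoint and converge to $s$. Define
\[
J(g)_i=\prod_{n\geq0}\gamma^ng_{i,n}\gamma^{-n},\qquad g\in K_\ell(I\times\N).
\]
The map $\gamma^n$ is obtained from $\gamma$ by replacing $b$ with $nb$. So each derivative of $\gamma^n$ on $[-\ell,\ell]$, and of $\gamma^{-n}$ on its image, is bounded by a polynomial in $n$, uniformly in $i$. The $C^r$ norm of the $n$-th factor is therefore $O((\nu(i)+n)^{-p})$ for all $r$ and $p$. Thus $J(g)_i$ is smooth, also at $s$, and $J$ is a homomorphism into $G(I)$. We have
\[
J(g)=g|_{n=0}\cdot\gamma J(Sg)\gamma^{-1},
\]
with commuting factors. Hence $Jy=y|_{n=0}+JSy$, and so $y|_{n=0}=0$.

Apply this with $I\times\N$ in place of $I$ to the pull-back of $y$ under $(i,n,m)\mapsto(i,n+m)$. We get $y=0$, so $1-S$ is injective.

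Now let $y\in\pi_qK_\ell(I\times\N)$ be arbitrary. The sequence $a(\mu)=2\sum_{m\geq\mu}\ell(m)$ is rapid. The factors of
\[
J'(g)_{i,n}=\prod_{m\geq n}\tau_{a(\nu(i)+m)}\,g_{i,m}\,\tau_{-a(\nu(i)+m)}
\]
have disjoint supports and rapidly decreasing norms. So $J'$ is a homomorphism into $G(I\times\N)$. Separating the first factor gives $J'y=y+SJ'y$. Hence $1-S$ is onto.

\bigskip

The role of the rational points is played by the subsheaf $\E_0\subset\E$ spanned by the families whose values are powers of $2$ or zero. Let $V$ be the free sheaf on the integer families $j$ satisfying $j\geq c\nu$ for some $c>0$.

\stat{Lemma 3.4.} \textit{The maps $[j]\mapsto[j]-2[j+1]$ and $[j]\mapsto2^{-j}$ form an exact sequence $0\to V\to V\to\E_0\to0$.}

\pf The second map is clearly onto. After a finite partition of the index set, a section of $V$ has the form $\sum_{s=1}^mq_s[j_s]$ with $j_1<\dots<j_m$ and $q_s\neq0$. The term $q_1[j_1]$ survives under the first map, which is therefore injective. Suppose that $\sum q_s2^{-j_s}=0$ and $m>0$. Then $m\geq2$ and $j_2-j_1$ is bounded, since otherwise the first term could not be cancelled. After another partition $j_2-j_1$ is constant. The relations $[j]=2[j+1]$ now merge the first two terms, and we finish by induction on $m$.

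\stat{Theorem 3.1.} \textit{Let $F=\E/\E_0$, or $F=\Lambda^k\E$ with $k\geq2$. Then $[F,\fL G]^\cJ_q=0$ for all $q$.}

\pf Call $\sigma:F\to\widehat F$ a \textit{contraction} if $S\sigma=\sigma$ and $e\sigma=\id$. The assertion holds for every sheaf with a contraction. Indeed, for $\eta:F[q]\to\fL G$ we have $(1-S)\widehat\eta\sigma=0$. By Lemma 3.3, $1-S$ is a quasi-isomorphism of $\widehat{\fL G}$. Hence $\widehat\eta\sigma=0$ and $\eta=e\widehat\eta\sigma=0$.

The sheaf $\Lambda^k\E$ has a finite filtration with quotients $\Lambda^p\E_0\otimes\Lambda^{k-p}(\E/\E_0)$. Each quotient is a direct summand of one of the sheaves
\[
F'=F_1\otimes\dots\otimes F_{k-1}\otimes(\E/\E_0),\qquad F''=\E_0^{\otimes(k-2)}\otimes\Lambda^2\E_0,
\]
where each $F_s$ is $\E_0$ or $\E/\E_0$. So it is enough to contract $F'$, including the case $k=1$, and $F''$.

Let $\{b\}_m$ be $b$ minus the nearest multiple of $2^{-m}$, with ties resolved towards zero. On $F'$ put
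\[
\sigma(a_1\otimes\dots\otimes a_{k-1}\otimes b)=2^{-n}a_1\otimes\dots\otimes2^{-n}a_{k-1}\otimes2^{(k-1)n}\{b\}_{kn}.\tag{3.2}
\]
The last factor is exponentially small in $\nu+n$, because
\[
2^{(k-1)n}\min(|b|,2^{-kn})\leq|b|^{1/(2k)}\,2^{-n/2}.
\]
If $b$ is a power of $2$, this factor is zero or a power of $2$. Moreover, the families
\[
2^{(k-1)n}\bigl(\{b+b'\}_{kn}-\{b\}_{kn}-\{b'\}_{kn}\bigr),\qquad
2^{(k-1)n}\bigl(\{b\}_{k(n+1)}-\{b\}_{kn}\bigr)
\]
lie in $\E$ and are bounded integer multiples of $2^{-n-k}$. Hence they lie in $\E_0$. The first inclusion shows that (3.2) is additive in $b$, hence $\Q$-linear and well defined. The second shows that $S\sigma=\sigma$. Clearly $e\sigma=\id$.

On $F''$, for $j\leq j'$, send $a_1\otimes\dots\otimes a_{k-2}\otimes(2^{-j}\wedge2^{-j'})$ to
\[
2^{-n}a_1\otimes\dots\otimes2^{-n}a_{k-2}\otimes\bigl(2^{-j-n}\wedge2^{-j'+(k-1)n}\bigr)
\]
on the set where $kn\leq j'-j$, and to zero elsewhere. Extend by antisymmetry. All factors are exponentially small. Within a bounded distance of the boundary $kn=j'-j$, the last two entries have finitely many possible ratios, all rational, so their wedge product is zero. Away from this boundary, multilinearity shows that the formula is invariant under $S$ and respects the relations of Lemma 3.4. Thus it defines a contraction.

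\head{4. Auxiliary results on periodic families}

In this section we carry Theorem 3.1 over from $G$ to $\Pi$. Fix $F=\E^{\otimes k}$ with $k\geq1$, and write $h(\Gamma)=h_q(F,\Gamma)$. We use only scales with $\log(1/L)=O(\sqrt\nu)$; they are cofinal. A sequence $w$ with $|w|\leq2^{O(\sqrt\nu)}$ acts on $F$ by multiplication in the first factor. We denote the induced operation on $h(\Gamma)$ by $\eta\mapsto\eta\cdot w$.

\stat{Lemma 4.1.} (a) \textit{There is a homomorphism $c_L:h(P_L)\to h(G_L)$ such that $c_LA_L\eta=\eta$ for all $\eta\in h(K_L)$.}

(b) \textit{If $\ell\prec L$, $M=L/\ell$ and $\eta\in h(K_\ell)$, then $A_\ell\eta=A_L(\eta\cdot M)$ in $h(P_L)$.}

\pf (a) The second projection $P_L\times_{\Pi_L}P_L\to P_L$ has kernel $G_L$ and is split by the diagonal. So the value of $h$ on this fibre product is $h(G_L)\oplus h(P_L)$. Let $c_L$ be the first component of the map induced by $p\mapsto(p,\tau_Lp\tau_{-L})$. The required equality follows from (2.3) and Lemma 2.1(a).

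(b) For a sheaf $E$ let $E^M(I)=E(\{(i,j):0\leq j<M\})$, where $(i,j)$ has weight $\nu(i)$. This operation is exact, so $\eta$ gives a morphism $F^M[q]\to\fL(K_\ell^M)$. An integer function $w(j)=w(\nu,j)$ with $|w|\leq M$ defines a map $F\to F^M$ by multiplication. Compose these two morphisms with the map induced by
\[
K_\ell^M\to P_L,\qquad(g_j)\mapsto\prod_{m\geq0}\ \prod_{0\leq j<M}\tau_{mL+j\ell}\,g_j\,\tau_{-mL-j\ell}.
\]
We obtain a class $B(w)\in h(P_L)$, additive in $w$. Let $\varepsilon$ be the indicator function of $j=0$. Then $B(1)=A_\ell\eta$ and $B(M\varepsilon)=A_L(\eta\cdot M)$.

Take $w(j)=M-1-j$, and put $w'(0)=0$ and $w'(j)=w(j-1)$ for $j>0$. As $w(M-1)=0$, the classes $B(w)$ and $B(w')$ are images of one class in $h(K_\ell^{M-1})$ under homomorphisms conjugate by $\tau_\ell$. Since $\ell\prec L$, we may replace $\tau_\ell$ by a cut-off in $P_L(\N)$. Hence $B(w')=B(w)$. It remains to note that $w'-w=1-M\varepsilon$.

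\bigskip

By part (b), the class $A_L(\eta\cdot L)\in h(P)$ does not depend on the choice of a sufficiently large $L$. This defines a homomorphism
\[
\delta:h(G)\to h(P),\qquad\delta\eta=A_L(\eta\cdot L).
\]

\stat{Lemma 4.2.} \textit{The map $\delta$ is an isomorphism. It commutes with $T$ and with permutations of the factors of $F$. Moreover, $D$ acts on $h(P)$ as multiplication by $1/2$.}

\pf Suppose that $\delta\eta=0$. By Lemmas 2.1(d) and 4.1(b), $A_L(\eta\cdot L)=0$ in $h(P_L)$ for some $L$. Applying $c_L$ gives $\eta\cdot L=0$, and so $\eta=0$.

We turn to surjectivity. The image of $\delta$ contains the image of every $A_L$, because $A_L\eta=\delta(\eta\cdot L^{-1})$. Let $P^-_\ell$ be the mirror image of $P_\ell$, whose elements are periodic on the left and trivial on the right. Put $C_\ell=P_\ell\times_{\Pi_\ell}P_\ell^-$ and $C=\bigcup C_\ell$. For $\ell\prec L$ define $\kappa:C_\ell\to K_L$ by
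\[
\kappa(p,p')=\begin{cases}\tau_{-L/4}\,p\,\tau_{L/4}&\text{on }(-\infty,0],\\ \tau_{L/4}\,p'\,\tau_{-L/4}&\text{on }[0,\infty).\end{cases}
\]
On $[-L/8,L/8]$ both expressions equal the common periodic part of $p$ and $p'$, so $\kappa$ is a homomorphism. On the kernel $G_\ell$ of $C_\ell\to P_\ell$ it is conjugation by a translation. It follows that $h(G)\to h(C)$ is injective in every degree. By the long exact sequence, $h(C)\to h(P)$ is onto.

Thus every class in $h(P)$ has the form $\varphi\xi$, where $\xi\in h(C_\ell)$ for some $\ell\prec L$ and $\varphi(p,p')=\tau_{-L/2}\,p\,\tau_{L/2}$. Compare $\varphi$ with $\psi=A_L\kappa$. For $c\in C_\ell$, the maps $\varphi(c)$ and $\psi(c)$ agree on $(-\infty,-3L/4]$ and within $L/8$ of each point $mL$, $m\geq0$. Both commute with $\tau_L$ on $[0,\infty)$. Hence $\varphi(c)\psi(c)^{-1}$ lies in the group
\[
K'=\{\tau_{-L/2}\,g_1\tau_{L/2}\cdot\tau_{L/2}A_L(g_2)\tau_{-L/2}:\ g_1,g_2\in K_L\}\cong K_L\times K_L .
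\]
The action of $C_\ell$ on $K'$ through $\psi$ is locally inner. The maps $\varphi$ and $\psi$ factor through two sections of $K'\rtimes C_\ell\to C_\ell$. By Lemma 2.1(c), $\varphi\xi-\psi\xi$ comes from $h(K')=h(K_L)\oplus h(K_L)$. The first summand maps to zero in $h(P)$ by the proof of Lemma 3.2. The second summand maps into the image of $A_L$, which also contains $\psi\xi$. So $\delta$ is onto.

The operator $T$ merely replaces $L$ by a shifted scale, so it commutes with $\delta$. By Lemma 3.2,
\[
D\delta\eta=A_{2L}(D\eta\cdot L)=\tfrac12\delta D\eta=\tfrac12\delta\eta .
\]

Finally, Lemma 4.1 holds whichever factor of $F$ is used for multiplication. Applying $c_L$ to part (b), we see that $\eta\cdot(L/\ell)\in h(G)$ is the same for all factors. Given $\eta\in h(K_{\ell_0})$ and $\ell_0\prec L\prec L'$, use this for the pair of scales $LL'\prec L'$. It shows that $\eta\cdot L^{-1}$, and hence $\eta\cdot L$, is the same in $h(G)$ for all factors. The class $A_L\eta'=\delta(\eta'\cdot L^{-1})$ depends only on the image of $\eta'$ in $h(G)$. Therefore $\delta$ does not depend on the chosen factor, and it commutes with permutations.

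\stat{Theorem 4.1.} \textit{For $k\geq2$ and all $q$ we have $[\Lambda^k\E,\fL\Pi]^\cJ_q=0$.}

\pf By Theorem 3.1 and (2.1), $1-T$ is invertible on $h_q(\Lambda^k\E,G)$ for every $q$. Taking alternating parts in Lemma 4.2, we find that it is invertible on $h_q(\Lambda^k\E,P)$. By (3.1) it is invertible on $h_q(\Lambda^k\E,\Pi)$. Now use (2.1) again.

\head{5. Godbillon--Vey class realization}

Theorem 4.1 removes the higher obstructions. We still need a starting cycle, and it comes from the following computation. Let $\Sigma$ be the group of families $g$ in $SL_2(\R)$, indexed by $\N$, such that $g-1$ is exponentially small.

\stat{Lemma 5.1.} \textit{The group $\Sigma$ is perfect. In its universal central extension, the rotations $r(t)$, $t\in\E(\N)$, have lifts $R(t)$ such that $R(t)^2R(2t)^{-1}$ has order at most $2$.}

\pf Each element of $\E(\N)$ is divisible in $\E(\N)$ by $s=2^{-c\nu}$ for all small $c>0$. We also have
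\[
x_+(a)x_-(b)=x_-(b/v)\,d(v)\,x_+(a/v),\qquad v=1+ab .
\]
Hence the matrices $x_\pm(a)$ generate $\Sigma$, and $\Sigma$ is perfect by (2.4).

Let $U$ be the preimage of the upper unipotent subgroup in the universal central extension. Let $m_s$ denote the action of $d(\sqrt{1+s})$ on $U$ by conjugation. The commutator of lifts of $x_+(a)$ and $x_+(a')$ is a biadditive function $\langle a,a'\rangle$, invariant under $m_s$ and $m_{-s}$. Adding the two resulting identities gives $\langle2sa,sa'\rangle=0$. So $U$ is abelian.

Define $X(a)$ by applying $m_s-1$ to any lift of $x_+(a/s)$. The operators $m_s$ commute with one another. Hence $X(a)$ does not depend on $s=2^{-c\nu}$ for small $c$. It is a lift of $x_+(a)$, additive in $a$ and equivariant under diagonal matrices. Define lifts $Y(b)$ of $x_-(b)$ in the same way. The automorphism $w$ induced by $\mathrm{diag}(1,-1)$ sends $X(a)$ to $X(-a)$ and $Y(b)$ to $Y(-b)$.

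Define a lift $Z=Z(a,b)$ of $d(v)$ by
\[
X(a)Y(b)=Y(b/v)\,Z\,X(a/v).\tag{5.1}
\]
Inverting (5.1) and using equivariance, we get $X(-av)Y(-b/v)=Y(-b/v^2)ZX(-a)$. This says that $Z(-av,-b/v)=Z$. Conjugate by a lift of $d(v^{-1/2})$. This lift commutes with $Z$, since its square is $Z^{-1}$ times a central element. We obtain $Z(-a,-b)=Z(a,b)$, that is, $wZ=Z$.

By (5.1), every word in the elements $X$ and $Y$ can be written as $Y(b)Z'X(a)$, where $Z'$ is a product of elements $Z$. If the word is central, then $a=b=0$, so it is fixed by $w$. Put
\[
R(t)=X(-\tan\tfrac t2)\,Y(\sin t)\,X(-\tan\tfrac t2).
\]
Then $wR(t)=R(t)^{-1}$. So $w$ both fixes and inverts the central element $R(t)^2R(2t)^{-1}$.

\bigskip

A group $\Gamma$ of increasing diffeomorphisms of $\R$ gives a flat $\R$-bundle over $B\Gamma$, and hence a map $B\Gamma\to\BG$. Up to a universal nonzero factor, the pull-back of $\gv$ is represented by the Bott--Thurston cocycle (see \cite{Bo,Ts92a})
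\[
\omega(f,g,h)=\int_0^{h(0)}\beta(f,g),\qquad\beta(f,g)=\log(f'\circ g)\,d\log g' .\tag{5.2}
\]
Evaluating (5.2) at each index, and using the Hurewicz map, we get $\omega:\pi_3\Pi\to\mathcal R$. On $P$ the cocycle is the coboundary of $\pm\int_{-\infty}^0\beta$. By (3.1), $\omega$ factors through $\partial$. We also write $\omega$ for the resulting map $\pi_2G\to\mathcal R$.

\stat{Lemma 5.2.} \textit{There is a class $\theta\in\pi_2G(\N)$ with $\theta=2T\theta$ and $\omega(\theta)=c_02^{-\nu}$, where $c_0\neq0$ is a constant and $T$ is the pull-back under $\nu\mapsto\nu+1$.}

\pf Put $\rho=2^{-\lfloor\sqrt\nu\rfloor}$. The homomorphisms $j_\rho,j_{\rho/2}:\Sigma\to\Pi_\rho(\N)$ lift to the universal central extensions, and $j_\rho r(t)=j_{\rho/2}r(2t)$. Hence
\[
z(t)=j_\rho R(t)\cdot j_{\rho/2}R(2t)^{-1}
\]
is central and defines a class in $H_2(\Pi_\rho(\N);\Q)$. By Lemma 5.1, $z(2t)=2z(t)$. Since $\tau_\rho$ commutes with $\Pi_\rho$, we have the product class $z(t)\times[\tau_\rho]\in H_3(\Pi(\N);\Q)$.

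The Hurewicz map from $\pi_3\Pi(\N)$ to this group is onto, and its kernel is spanned by Whitehead products of elements of $\pi_2\Pi(\N)$. These elements lift to $P$, because $G$ is perfect. So $\partial$ is well defined on $H_3(\Pi(\N);\Q)$. Put
\[
\theta=\partial\bigl(z(2^{-\nu})\times[\tau_\rho]\bigr).
\]
The shift $T$ halves $2^{-\nu}$. It leaves $\rho$ unchanged on one part of $\N$ and halves it on the other. The latter change is conjugation by a dilation, and by Lemma 3.2 it has no effect on the class in $\pi_2G$. Thus $T\theta=\theta/2$.

The form $\beta$ vanishes if either argument is a translation. Hence $\omega(\theta)$ is, up to sign, the value on $z(2^{-\nu})$ of the cocycle $\int_0^\rho\beta$. This cocycle is invariant under rescaling, so we take the period to be $\pi$. The corresponding Lie algebra cocycle is $\int_0^\pi(f'g''-g'f'')\,dx$. The two copies of $\mathfrak{sl}_2$ are spanned by $\partial_x$, $\cos2mx\,\partial_x$ and $\sin2mx\,\partial_x$, with $m=1,2$. The last two fields have bracket $2m\,\partial_x$, and the cocycle takes the value $8\pi m^3$ on them.

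Over each copy of $SL_2$, the central extension defined by $\int\beta$ has a smooth local splitting. By the computation just made, this splitting sends $\tau_t$ to $(\tau_t,\pm4\pi m^2t)$, with a sign independent of $m$. By universality, these are the images of the two lifts that define $z(t)$. So the value on $z(t)$ is $\pm12\pi t$.

\stat{Lemma 5.3.} \textit{There is a class $\xi\in[\E,\fL\Pi]^\cJ_2$ whose induced map $\xi:\E\to\pi_3\Pi$ satisfies $\omega(\xi(a))=c_0a$.}

\pf Represent $\theta$ by a cycle $y$ in $\fL G(\N)$, and choose $y'$ with $dy'=y-2Ty$. A generator $[j]$ of $V(I)$ is a map $j:I\to\N$ with $j\geq c\nu$, and our groups are functorial for such maps. The rules $[j]\mapsto j^*y'$ and $[j]\mapsto j^*y$ define a chain map on the complex $V\to V$ of Lemma 3.4. This gives a morphism $\E_0[1]\to\fL G$. By Theorem 3.1 it extends to $\zeta\in[\E,\fL G]^\cJ_1$.

The additive map $a\mapsto\omega(\zeta(a))-c_0a$ vanishes on $\E_0$, so it is a morphism $\E/\E_0\to\mathcal R$. The sheaf $\E/\E_0$ has the contraction (3.2), and an $S$-invariant section of $\widehat{\mathcal R}$ is zero. As in Theorem 3.1, the morphism vanishes.

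Now consider (3.1) with $F=\E$ and $q=2$. The operator $D$ is $1/2$ on the left term and $1$ on the right term. So $\zeta$ has exactly one $D$-invariant lift in $h_2(\E,\Pi)$. Since $T$ fixes $\zeta$ and commutes with $D$, it fixes this lift. By (2.1), the lift comes from a class $\xi\in[\E,\fL\Pi]^\cJ_2$. Finally, $\omega\xi=\omega\zeta$.

\bigskip

We can now answer the question (1.1).

\stat{Theorem 5.1.} \textit{For every finite CW complex $M$ and every $u\in H^3(M;\R)$, there is a map $f:M\to\BG$ with $f^*\gv=u$.}

\pf Choose a resolution $Q$ of $\E$ on $\cJ$ by sums of sheaves $\Q[I]$, and form the coalgebra $\bigoplus_k\mathrm{Sym}^k(Q[3])$. Its $k$-th summand is a projective resolution of $\Lambda^k\E[3k]$. We construct maps $t_k:\mathrm{Sym}^k(Q[3])\to\fL\Pi$ of degree $-1$, for $k\geq1$, such that
\[
dt_k=-\tfrac12\sum_{i+j=k}[t_i,t_j]\tag{5.3}
\]
in the convolution Lie algebra. Let $t_1$ represent $\xi$. Suppose that $k\geq2$ and that $t_1,\dots,t_{k-1}$ have been found. The right side of (5.3) is a cycle by the Jacobi identity, and it is a boundary by Theorem 4.1. This gives $t_k$.

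For each $I$, the sum of the $t_k$ gives a twisting cochain from $\mathrm{Sym}(Q(I)[3])$ to $\fL\Pi(I)$. The first is a coalgebra model of $K(\E(I),3)$. By \cite{Qu} we obtain a map
\[
K(\E(I),3)\to X_\Q,\qquad X=B\Pi(I)^+,\tag{5.4}
\]
which induces $\xi$ on $\pi_3$.

Write $u=\sum_{j=1}^mb_ju_j$ with $b_j\in\R$ and integral classes $u_j$. Take
\[
I=\{(\nu,a_1,\dots,a_m)\in\N\times\R^m:\ |a_j|\leq2^{-\nu}\}.
\]
The coordinates $a_j$ are sections of $\E(I)$, so (5.4) gives a map $K=K(\Z^m,3)\to X_\Q$. Let $W$ be a finite skeleton of $K$ of dimension greater than $\max(3,\dim M)$.

The obstructions to lifting this map through the Moore--Postnikov tower of $X\to X_\Q$ lie in the reduced cohomology of $K$ with torsion coefficients. Each such class is killed by the self-map of $K$ given by a suitable positive integer. Indeed, $K$ has finite type, and the direct limit $K(\Q^m,3)$ of these self-maps has no reduced homology modulo any prime. Only finitely many stages matter for $W$. So, after composing with multiplication by some $N\geq1$, we get a map $W\to X$. On the image of the $j$-th generator of $H_3(W;\Z)$, the cocycle $\omega$ has the value $c_0Na_j$.

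Regard $X$ as $B\Pi(I)$ with cells of dimensions $2$ and $3$ attached. The image of $W$ lies in a finite subcomplex $X_1$. Put $X_0=X_1\cap B\Pi(I)$. Enlarging $X_1$, we may assume that the images of the $m$ generators are homologous in $X_1$ to cycles in $X_0$. The complex $X_0$ involves only finitely many families and relations between them. Hence there is a $\nu_0$ such that evaluation at any index $(\nu_0,a_1,\dots,a_m)$ gives a flat $\R$-bundle over $X_0$, for which (5.2) takes the values $c_0Na_j$ on these cycles.

The space $\BG$ is $2$-connected \cite{Ma73,Th74}, so the resulting map $X_0\to\BG$ extends over $X_1$. Thus, whenever $|a_j|\leq2^{-\nu_0}$, there is a map $W\to\BG$ with Godbillon--Vey periods $c_1a_1,\dots,c_1a_m$. Here $c_1\neq0$ does not depend on the $a_j$. Take $a_j=b_j/(c_1n)$ with a large integer $n$, and compose with the map $M\to W$ classifying $(nu_1,\dots,nu_m)$. The composite is the required map $f$.

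\bigskip

To pass to foliations we use the following result.

\stat{Theorem 5.2} (Thurston \cite{Th76}). \textit{Let a closed manifold carry a cooriented hyperplane field and a cooriented $C^\infty$ Haefliger structure of codimension one. Then it has a $C^\infty$ foliation which is homotopic to the first as a plane field and to the second as a Haefliger structure.}

\bigskip

Theorems 5.1 and 5.2 together give the next statement.

\stat{Theorem 5.3.} \textit{Let $M$ be a closed connected manifold of Euler characteristic zero, and let $u\in H^3(M;\R)$. Then $M$ has a cooriented $C^\infty$ foliation of codimension one with Godbillon--Vey class $u$. It can be found in any given homotopy class of cooriented hyperplane fields.}

\stat{Remark 1.} The contraction (3.2) depends on binary digits. So the construction does not vary smoothly with $u$, in agreement with the theorem of \cite{GFF} quoted in the Introduction.

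\stat{Remark 2.} The infinite compositions of Lemma 3.3 leave the piecewise linear and the real analytic categories. In the first of these, the analogue of Theorem 5.1 is false by \cite{Ts92}. We make no claim about the second, nor about the kernels of the maps (1.2).

\bigskip

We end with the two forms in which the problem was originally posed.

\stat{Corollary 5.1.} \textit{Every pair $(a,b)\in\R^2=H^3(S^3\times S^3;\R)$ is the Godbillon--Vey class of a $C^\infty$ codimension one foliation of $S^3\times S^3$.}

\bigskip

This is a special case of Theorem 5.3.

\stat{Corollary 5.2.} \textit{The discontinuous invariant (1.2) is surjective for every $k$. If $\varphi_1,\dots,\varphi_k:\R\to\Q$ are linearly independent additive functions, then $\varphi_1(\gv)\cdots\varphi_k(\gv)\neq0$ in $H^{3k}(\BG;\Q)$.}

\pf A class in $H_{3k}(K(\R,3);\Z)$ is carried by a finite subcomplex $M$. By Theorem 5.1, the inclusion of $M$ factors up to homotopy through $\gv:\BG\to K(\R,3)$. This proves surjectivity. On a preimage of $a_1\wedge\dots\wedge a_k$ the product takes the value $\pm\det(\varphi_i(a_j))$, which is nonzero for suitable $a_1,\dots,a_k$.

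\end{document}
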